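\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{times}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\DV}{DV}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\unsat}{unsat}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}

\renewcommand{\vec}[1]{\boldsymbol{#1}}

\begin{document}

\title[Computing the covering radius]{Super-exponential lower bounds for computing the covering radius of a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shortest and closest vectors in a lattice of rank $d$ can be found in time $2^{O(d)}$. We show that the covering radius is harder. Under the Exponential Time Hypothesis, computing it takes time $d^{\Theta(d)}$, even if a relative error of $d^{-15}$ is allowed. Under the gap version of the hypothesis, a small constant relative error $\varepsilon$ costs $(1/\varepsilon)^{\Theta(d)}$.
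\end{abstract}

\maketitle

\section*{Background}

Let $\Lambda$ be a lattice of rank $d$ in a Euclidean space with norm $\|\cdot\|$. Its \textit{covering radius} $\mu(\Lambda)$ is the largest distance from a point of its linear span to $\Lambda$. A point attaining this distance is a \textit{deep hole}. The points of the span that have the origin as a closest lattice point form the \textit{Voronoi cell} $\DV(\Lambda)$. Every vertex of $\DV(\Lambda)$ is the center of an empty sphere, and the lattice points on that sphere span a \textit{Delone polytope}. So $\mu(\Lambda)$ is the largest norm of a vertex of the Voronoi cell, and also the largest circumradius of a Delone polytope. A general reference is \cite{cs}.

Kannan \cite{kannan} solved the shortest and the closest vector problem in time $d^{O(d)}$. This was lowered to $2^{O(d)}$ by Ajtai, Kumar and Sivakumar \cite{aks} for the first problem, and by Micciancio and Voulgaris \cite{mv} for both. The latter authors compute the facets of $\DV(\Lambda)$, of which there are at most $2(2^d-1)$. The covering radius depends on the vertices, of which there may be $(d+1)!$, and the known general method for computing it enumerates them (see \cite{dsv09}). It has remained open whether the covering radius, too, can be computed in single exponential time.

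Throughout, a lattice is given by a rational basis, and running times are stated up to a factor polynomial in the length of the input. An algorithm \textit{approximates the covering radius within} $1+\varepsilon$ if it returns a number between $\mu(\Lambda)$ and $(1+\varepsilon)\mu(\Lambda)$.

We use two standard hypotheses. By a \textit{$B$-formula} we mean a conjunction of clauses with three literals each, repetitions allowed, in which every variable occurs in at most $B$ clauses. We write $s$ for the number of clauses of such a formula $\varphi$, and $\unsat(\varphi)$ for the least fraction of them that an assignment leaves unsatisfied. By the sparsification lemma \cite{ipz}, the \textit{Exponential Time Hypothesis} of Impagliazzo and Paturi \cite{ip} can be stated as follows.
\begin{itemize}
\item[] (ETH) There are constants $B$ and $\kappa>0$ such that satisfiability of $B$-formulas cannot be decided in time $O(2^{\kappa s})$.
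\end{itemize}
Its gap version is due to Dinur \cite{dinur} and to Manurangsi and Raghavendra \cite{mr}. The bound on the occurrences is obtained by the reduction in \cite{py}.
\begin{itemize}
\item[] (Gap-ETH) There are constants $B$ and $\delta,\kappa>0$ such that satisfiable $B$-formulas cannot be distinguished in time $O(2^{\kappa s})$ from those with $\unsat(\varphi)\ge\delta$.
\end{itemize}

\section*{Bounds for running time}

Guruswami, Micciancio and Regev \cite{gmr} began the systematic study of the complexity of the covering radius. They showed that deciding $\mu(\Lambda)\le r$ is in the class $\Pi_2$, and that any constant approximation factor can be reached in time $2^{O(d)}$. Haviv and Regev \cite{hr} proved $\Pi_2$-hardness in the $\ell_p$ norm for large $p$, and Bennett and Ly \cite{bl} proved NP-hardness for $p>35.32$. In the Euclidean norm even NP-hardness, conjectured in \cite{micciancio}, was open until Vallentin \cite{vallentin} recently showed that the problem is $\Pi_2$-complete.

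Hardness of this kind is compatible with single exponential time, since a quantified Boolean formula in $d$ variables can be evaluated in time $2^d$. We know of no earlier lower bound for the covering radius, conditional or not, that exceeds $2^{\Omega(d)}$. We prove two such bounds.

\begin{theorem}
Assume ETH. There is a constant $c>0$ such that no algorithm approximates the covering radius of lattices of rank $d$ within $1+d^{-15}$ in time $O(d^{cd})$. This holds even for integral bases whose entries are bounded by a fixed polynomial in $d$.
\end{theorem}

\begin{theorem}
Assume Gap-ETH. There are constants $c,\varepsilon_0>0$ such that, for every fixed $0<\varepsilon\le\varepsilon_0$, no algorithm approximates the covering radius of lattices of rank $d$ within $1+\varepsilon$ in time $O\bigl((1/\varepsilon)^{cd}\bigr)$.
\end{theorem}

Both bounds match known algorithms up to the constant $c$. We recall these algorithms in the proofs of the following two corollaries.

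\begin{corollary}
Under ETH, the time needed to compute $\mu(\Lambda)^2$ exactly is $d^{\Theta(d)}$.
\end{corollary}

\begin{proof}
Theorem 1 gives the lower bound. For the upper bound, compute by \cite{mv} the $2^{O(d)}$ lattice vectors $\vec v$ whose inequalities $2\langle\vec x,\vec v\rangle\le\|\vec v\|^2$ define the facets of $\DV(\Lambda)$. A lexicographic perturbation of the right-hand sides gives a simple polytope. Each of its vertices is determined by $d$ independent vectors $\vec v_1,\dots,\vec v_d$ from the list. The simplices $\conv\{\vec 0,\vec v_1,\dots,\vec v_d\}$ lie in different normal cones, so they have disjoint interiors. They have volume at least $\det\Lambda/d!$, and they are contained in $2\DV(\Lambda)$, which has volume $2^d\det\Lambda$. So the simple polytope has at most $2^d d!$ vertices. They can be listed by pivoting in time $2^{O(d)}$ each (cf.\ \cite{af}). Setting the perturbation to zero gives all vertices of $\DV(\Lambda)$.
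\end{proof}

\begin{corollary}
Under Gap-ETH, the time needed to approximate $\mu(\Lambda)$ within $1+\varepsilon$, for fixed $\varepsilon\le\varepsilon_0$, is $(1/\varepsilon)^{\Theta(d)}$. The implied constants do not depend on $\varepsilon$.
\end{corollary}

\begin{proof}
Theorem 2 gives the lower bound. The upper bound is the method of \cite{gmr}. Let $t=\lceil1/\varepsilon\rceil+1$, and let $\mu'$ be the largest distance from a point of $\frac1t\Lambda$ to $\Lambda$. It is found by solving $t^d$ closest vector problems, each in time $2^{O(d)}$. Since $\frac1t\Lambda$ has covering radius $\mu(\Lambda)/t$, we have $\mu'\le\mu(\Lambda)\le\mu'+\mu(\Lambda)/t$. Hence $\mu'\le\mu(\Lambda)\le(1+\varepsilon)\mu'$.
\end{proof}

Our construction rests on an idea that Santos, Sch\"urmann and Vallentin \cite{ssv} used to build Delone simplices of large volume. They form an orthogonal product of lattices, whose Delone polytopes are products, and then perturb the quadratic form so that these products break into smaller Delone polytopes. They keep track of the volumes of the pieces, and we keep track of their circumradii. Our product has one class of deep holes for each choice of cyclic orders on several blocks of coordinates, and all these holes are equally deep. A cyclic order on $N$ coordinates stores about $N\log N$ bits. The perturbation is designed so that a hole loses depth unless the stored bits satisfy a given formula.

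The study of circumradii under small changes of the form goes back to Barnes and Dickson \cite{bd}; see also \cite{dsv12}. Packing logarithmically many bits into one object is the usual route to super-exponential lower bounds \cite{lms}. The grouping of clauses and the guessing of multiplicities below are adapted from the work of Cygan et al.\ \cite{cygan} on subgraph isomorphism.

\section*{Perturbing a product of lattices}

Let $N\ge4$ be even, let $\vec 1\in\R^N$ be the all-ones vector, and put
\[
L=\{2N\vec v-2(v_1+\dots+v_N)\vec 1:\vec v\in\Z^N\}.
\]
This is the lattice $A_{N-1}^*$ scaled by $2N$. Its Voronoi cell is a permutohedron. The vertices are the $N!$ vectors having the entries $\pm1,\pm3,\dots,\pm(N-1)$ in some order (see \cite[Chapter 21]{cs}).

Let $\vec w$ be such a vertex. A \textit{rotation} of $\vec w$ is obtained by adding the same even number to all entries and reducing them modulo $2N$ to the interval $(-N,N)$. There are $N$ rotations. They all lie in $\vec w+L$, because adding $2$ and reducing amounts to subtracting $2N\vec e_j-2\cdot\vec 1$, where $w_j=N-1$. Listing the coordinates by increasing entry defines a cyclic order, which is the same for all rotations. We call two coordinates \textit{neighbors} if they are consecutive in this order. In every rotation the entries $\pm1$ sit on a pair of neighbors, and each of the $N$ pairs of neighbors carries them in exactly one rotation.

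Now take the orthogonal product of $m$ \textit{blocks},
\[
\Lambda_0=\bigl(L\times(2\Z)^{4N}\bigr)^m\subset\R^{5Nm}.
\]
The Voronoi cell of a block is the product of the permutohedron and the cube $[-1,1]^{4N}$. All its vertices have squared norm
\[
R^2=N(N^2-1)/3+4N\le N^3.
\]
So every vertex $\vec c$ of $\DV(\Lambda_0)$ is a deep hole, and $\mu(\Lambda_0)^2=mR^2$. Let $S(\vec c)$ be the set of vectors obtained from $\vec c$ by rotating the $L$-part of each block and replacing all other entries by arbitrary signs $\pm1$. These vectors lie in $\vec c+\Lambda_0$ and have squared norm $mR^2$. The points of $\vec c-S(\vec c)$ are the vertices of the Delone polytope around $\vec c$, which is a product of $m$ simplices and a cube.

We write $A[\vec y]=\vec y^tA\vec y$. The error term in the next lemma is linear in $m$, which is essential for Theorem 2.

\begin{lemma}\label{perturb}
Let $A$ be a symmetric matrix of order $5Nm$ in which the absolute values in each row add up to at most $\Gamma$. Let $0<\eta\le1/(40\Gamma N^4)$ and $\Lambda=(I+\eta A)\Lambda_0$.
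\begin{enumerate}
\item[(a)] If some vertex $\vec c$ of $\DV(\Lambda_0)$ has $A[\vec\xi]\ge\tau$ for all $\vec\xi\in S(\vec c)$, then
\[
\mu(\Lambda)^2\ge mR^2+2\eta\tau.
\]
\item[(b)] If for every vertex $\vec c$ there is a random vector $\vec\xi\in S(\vec c)$ with $\E\,\vec\xi=\vec 0$ and $\E\,A[\vec\xi]\le\tau'$, then
\[
\mu(\Lambda)^2\le mR^2+2\eta\tau'+10^4\,m\,\eta^2\Gamma^2N^9.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operator norms of $A$ with respect to $\|\cdot\|$ and $\|\cdot\|_\infty$ are at most $\Gamma$. In particular $I+\eta A$ is invertible, and
\begin{equation}\label{mu}
\mu(\Lambda)^2=\max_{\vec x}\ \min_{\vec y\in\vec x+\Lambda_0}\bigl(\|\vec y\|^2+2\eta A[\vec y]+\eta^2\|A\vec y\|^2\bigr),
\end{equation}
where $\vec x$ ranges over the span of $\Lambda_0$ or, equivalently, over $\DV(\Lambda_0)$.

(a) Take $\vec x=\vec c$ and any $\vec y\in\vec c+\Lambda_0$. Reduce the entries in the $L$-parts of $\vec y$ modulo $2N$ to $(-N,N)$, and replace the other entries, which are odd, by their signs. The result is a vector $\vec\xi\in S(\vec c)$. In every coordinate,
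\[
(y_i-\xi_i)^2\le N(y_i^2-\xi_i^2).
\]
This is clear if $\xi_i=\sign y_i$. If $y_i=\xi_i+2Nt$ with $t\ne0$ and $|\xi_i|\le N-1$, it follows from
\[
y_i^2-\xi_i^2\ge4N|t|(N|t|-N+1)\ge4Nt^2.
\]
The vector $\vec y-\vec\xi$ is integral, so $\|\vec y-\vec\xi\|_1\le\|\vec y-\vec\xi\|^2$. Hence
\[
|A[\vec y]-A[\vec\xi]|\le2\Gamma N\|\vec y-\vec\xi\|_1+\Gamma\|\vec y-\vec\xi\|^2\le3\Gamma N^2\bigl(\|\vec y\|^2-\|\vec\xi\|^2\bigr).
\]
Since $6\eta\Gamma N^2\le1$, we get $\|\vec y\|^2+2\eta A[\vec y]\ge\|\vec\xi\|^2+2\eta A[\vec\xi]\ge mR^2+2\eta\tau$.

(b) Let $\vec x\in\DV(\Lambda_0)$, with components $\vec x_1,\dots,\vec x_m$ in the blocks. Write $\vec x_\alpha=\sum_i\lambda_i\vec b_i$ as a convex combination of the vertices of the Voronoi cell of its block. Let $\vec c_\alpha$ be a vertex with the largest coefficient $\lambda$. Distinct vertices have distance at least $2$, so
\[
R^2-\|\vec x_\alpha\|^2=\tfrac12\sum_{i,j}\lambda_i\lambda_j\|\vec b_i-\vec b_j\|^2\ge2\Bigl(1-\sum_i\lambda_i^2\Bigr)\ge2(1-\lambda).
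\]
Also $\|\vec x_\alpha-\vec c_\alpha\|_\infty\le2N(1-\lambda)$, and therefore
\begin{equation}\label{decay}
\|\vec x_\alpha\|^2\le R^2-\|\vec x_\alpha-\vec c_\alpha\|_\infty/N.
\end{equation}

Put $\theta=40\eta\Gamma N^4\le1$. Call the block $\alpha$ \textit{far} if $\|\vec x_\alpha-\vec c_\alpha\|_\infty>\theta$, and let $m'$ be the number of far blocks. Let $\vec\xi$ be the random vector given for $\vec c=(\vec c_1,\dots,\vec c_m)$. Define a random $\vec y\in\vec x+\Lambda_0$ by $\vec y_\alpha=\vec x_\alpha$ in far blocks and $\vec y_\alpha=\vec x_\alpha-\vec c_\alpha+\vec\xi_\alpha$ in the others. Then $\|\vec y\|_\infty\le N$. Using $\E\,\vec\xi=\vec 0$ and \eqref{decay}, we obtain
\begin{align*}
\E\|\vec y\|^2&\le mR^2+5N\theta^2m-\theta m'/N,\\
A[\vec y]-A[\vec\xi]&=(\vec y-\vec\xi)^tA(\vec y+\vec\xi)\le2\Gamma N\,(5N\theta m+10N^2m'),\\
\|A\vec y\|^2&\le5Nm\,\Gamma^2N^2.
\end{align*}
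In the expectation of the bracket in \eqref{mu}, the two terms with $m'$ cancel by the choice of $\theta$. What remains is at most
\[
mR^2+2\eta\tau'+m\eta^2\Gamma^2(8000N^9+800N^6+5N^3).
\]
Some value of $\vec y$ does at least as well as the expectation.
\end{proof}

\section*{Encoding a formula}

Both theorems follow from one reduction, which spends $O(1)$ dimensions on every $\ell$ clauses.

\begin{proposition}
For every $B$ there is a constant $C$ with the following property. Let $\ell$ and $1/\delta$ be positive integers, and let $\varphi$ be a $B$-formula with $s\ge18B^2\ell^216^\ell$ clauses. Put
\[
\varepsilon=\frac{\delta^2}{C\,2^{60\ell}}.
\]
Then there is a number $d$ with $s/\ell\le d\le45s/\ell$, and a list of at most $2^d$ pairs $(\Lambda,\sigma)$, each consisting of a lattice of rank $d$ and a rational number, such that:
\begin{enumerate}
\item[(a)] if $\varphi$ is satisfiable, then $\mu(\Lambda)^2\ge\sigma$ for at least one pair;
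\item[(b)] if $\unsat(\varphi)\ge\delta$, then $(1+\varepsilon)^2\mu(\Lambda)^2<\sigma$ for all pairs.
\end{enumerate}
The list can be produced in polynomial time per pair. The lattices have integral bases with entries bounded by a polynomial in $s/\delta$.
\end{proposition}

The rest of this section proves the Proposition. We set
\[
\Delta=3B,\quad k=4^\ell,\quad K=k\ell,\quad D=\Delta K,\quad N=3k,\quad m=\lceil2s/K\rceil.
\]
The assumption on $s$ reads $s\ge2\Delta^2K^2$, and $m\le3s/K$. The lattice $\Lambda_0$ has rank $d=m(5N-1)$, which lies between $14km$ and $15km$, and hence in the stated range.

\subsection*{Distributing the clauses}
Join two clauses by an \textit{edge} if they share a variable. This graph has maximum degree at most $\Delta$. A \textit{selection} picks one of the three literals of each clause. It \textit{violates} an edge if the literals picked at its two ends are negations of each other. A set of clauses is satisfiable if and only if it has a selection that violates no edge within the set.

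We distribute the clauses, one at a time, over $m$ blocks so that
\begin{enumerate}
\item[(i)] each block receives at most $K$ clauses,
\item[(ii)] clauses at distance $1$ or $2$ go to different blocks, and
\item[(iii)] any two blocks are joined by at most one edge.
\end{enumerate}
When placing a clause we avoid the full blocks, of which there are fewer than $s/K$. We avoid the at most $\Delta^2$ blocks that contain a clause within distance $2$. We also avoid the at most $\Delta^2K$ blocks already joined to a block that contains an adjacent clause. This excludes fewer than $s/K+2\Delta^2K\le m$ blocks, so one remains. The new edges lead to distinct blocks by (ii), and so (i)--(iii) are preserved.

Fill each block up to exactly $K$ clauses with clauses in fresh variables. Each block meets at most $D$ edges. Split block $\alpha$ into $k$ \textit{groups}, each an ordered list of $\ell$ clauses, and let $U_\alpha$ be the set of these groups. A selection on a group is a \textit{word} in $\{1,2,3\}^\ell$.

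A \textit{profile} specifies a multiset of $k$ words for each block. Since $3^\ell\le k$, there are at most $4^{km}\le2^d$ profiles. Our list has one pair for each profile, and from now on a profile is fixed. Let $V_\alpha$ be a set of $2k$ \textit{labels}, each carrying a word, with two labels for each of the $k$ members of the multiset of block $\alpha$. We use $J_\alpha=U_\alpha\cup V_\alpha$ to index the $N$ coordinates of the $L$-part of block $\alpha$. Thus a vertex of $\DV(\Lambda_0)$ determines a cyclic order on each $J_\alpha$, and all cyclic orders occur. Let $J$ be the disjoint union of the $J_\alpha$.

\subsection*{Testing the cyclic orders}
The intended cyclic orders put each group between two labels that carry its word. We define a quadratic polynomial $f$ on $\{0,1\}^J$ that detects flaws by looking at one pair of neighbors per block.

Let $e$ be an edge between a clause of $u\in U_\alpha$ and a clause of $u'\in U_\beta$. Let $F_e$ be the set of pairs $(v,v')\in V_\alpha\times V_\beta$ whose words, used on $u$ and $u'$, violate $e$. For $\vec a\in\{0,1\}^J$ put
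\[
X_\alpha=\sum_{u\in U_\alpha}a_u,\qquad Y_\alpha=\sum_{v\in V_\alpha}a_v,
\]
and let $f=\sum_\alpha f_\alpha+\sum_ef_e$, where
\begin{align*}
f_\alpha(\vec a)&=4D\,Y_\alpha(Y_\alpha-X_\alpha)-\sum_{\substack{\{u_1,u_2\}\subset U_\alpha\\ u_1\ne u_2}}a_{u_1}a_{u_2},\\
f_e(\vec a)&=X_\alpha X_\beta-a_ua_{u'}-\sum_{(v,v')\in F_e}a_va_{v'}.
\end{align*}
Consider the monomials of $f$ that contain a given variable $a_j$. The absolute values of their coefficients add up to at most $22Dk$ if $j$ is a label, and to at most $11Dk$ if $j$ is a group. Both numbers are smaller than $M=8DN$. In particular, changing one entry of $\vec a$ changes $f$ by at most $M$.

\begin{lemma}\label{yes}
If $\varphi$ is satisfiable, then there are a profile and cyclic orders such that $f(\vec a)\ge0$ whenever the support of $\vec a$ in each block is contained in a pair of neighbors.
\end{lemma}

\begin{proof}
Take a selection that violates no edge, and the profile formed by its words. Arrange each $J_\alpha$ in consecutive triples $v,u,v'$, where both labels carry the word of the group $u$. No two groups are neighbors, so $(X_\alpha,Y_\alpha)$ is one of
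\[
(0,0),\quad(1,0),\quad(1,1),\quad(0,1),\quad(0,2).
\]
In the first three cases $f_\alpha=0$. In the last two $f_\alpha\ge4D$. Every edge has $f_e\ge-Y_\alpha Y_\beta\ge-4$, so a block of the last two kinds pays for all edges that meet it.

For the remaining edges we claim $f_e\ge0$. This is clear if the sum over $F_e$ vanishes. Otherwise both blocks are of kind $(1,1)$, and the sum equals $1$. If $a_u=a_{u'}=1$, the two labels in the support would be neighbors of $u$ and $u'$ and would carry their words, so the selection would violate $e$. Hence $a_ua_{u'}=0$ and $f_e=0$.
\end{proof}

\begin{lemma}\label{no}
Let $\unsat(\varphi)\ge\delta$, and fix any profile and any cyclic orders. Choose a pair of neighbors $P_\alpha$ in each block, uniformly and independently. Then there is an $\vec a\in\{0,1\}^J$, depending on the chosen pairs and supported in their union, with
\[
\E f(\vec a)\le-\gamma m,\qquad\text{where }\gamma=\frac{\delta}{12D^2N^2}.
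\]
\end{lemma}

\begin{proof}
Call a block \textit{bad} if two of its groups are neighbors. In the other blocks, assign to each group one of its neighbors, which is a label. The words of these labels define a selection on the clauses outside the bad blocks. A \textit{defect} is a bad block or an edge violated by this selection. If we delete the clauses of all bad blocks and one end of each violated edge, the remaining clauses are satisfiable. So there are at least $\delta s/K\ge\delta m/3$ defects.

A defect occupies one or two blocks, and a block is occupied by at most $D$ defects. Say that two defects \textit{interfere} if they occupy a common block or blocks joined by an edge. A defect interferes with at most $2(D+1)D\le4D^2$ defects, itself included. We can therefore fix a family of at least $\delta m/(12D^2)$ defects, no two of which interfere.

Each defect of the family singles out a pair of neighbors in each block that it occupies. For a bad block we take two neighboring groups. For an edge we take, at either end, the group together with its assigned label. The defect is \textit{revealed} if these are the chosen pairs $P_\alpha$, which has probability at least $N^{-2}$. Let $\vec a$ be the indicator vector of the pairs of all revealed defects of the family.

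A revealed bad block has $f_\alpha=-1$. A revealed edge has $f_e=1-1-1=-1$, and its two blocks have $f_\alpha=f_\beta=0$. By (iii) and non-interference, every other edge has an end in a block where $\vec a$ vanishes. So all other terms of $f$ are zero, and $-f(\vec a)$ is the number of revealed defects.
\end{proof}

\subsection*{The perturbation}
We give each $j\in J$ five coordinates of $\R^{5Nm}$: the coordinate $w_j$ in the $L$-part of its block, and four coordinates $p_j,q_j,r_j,z_j$ in the factors $2\Z$ of that block. On $S(\vec c)$ the $w_j$ are odd and the others are signs. The role of $p_j,q_j$ is to detect whether $w_j=\pm1$. The $r_j$ store $\vec a$, relative to a global sign $\rho$ that is stored in the $z_j$.

For $\rho\in\{\pm1\}$ define
\begin{align*}
a_j&=(1+\rho r_j)/2,\\
g_j&=2p_jq_j-(p_j+q_j)w_j+\max\{2,\,2|w_j|-2\},\\
h_j&=a_j\bigl(1-\rho(p_j-q_j)/2\bigr),\\
\Phi&=M\sum_{j\in J}(g_j+h_j)+f(\vec a).
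\end{align*}
On $S(\vec c)$, the numbers $g_j$ and $h_j$ are nonnegative integers. If $|w_j|=1$, then $g_j=0$ exactly when $p_j=-q_j$. If $|w_j|\ge3$, then $g_j=0$ exactly when $p_j=q_j=\sign w_j$, and in that case $h_j=a_j$. Consequently,
\begin{equation}\label{cheat}
a_j=1\ \text{ and }\ |w_j|\ge3\quad\Longrightarrow\quad g_j+h_j\ge1.
\end{equation}

Next we turn $\Phi$ into a quadratic form. Since $\rho^2=1$, we have
\[
a_ia_j=\frac{1+\rho r_i+\rho r_j+r_ir_j}{4},\qquad
h_j=\frac{1+\rho r_j}{2}-\frac{(\rho+r_j)(p_j-q_j)}{4}.
\]
The sum of the terms $\max\{2,2|w_j|-2\}$ has the same value on all sets $S(\vec c)$, because in each block the $w_j$ are a permutation of fixed numbers. So on these sets
\[
\Phi=\Psi(\vec w,\vec p,\vec q,\vec r,\rho)-\tau,
\]
where $\tau$ is an explicit constant and $\Psi$ is a quadratic form with no term $\rho^2$. Let $A$ be the symmetric matrix of the form obtained from $\Psi$ by substituting
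\[
\rho=\frac1{mN}\sum_{j\in J}z_j.
\]

In $\Psi$, the monomials containing a given one of $w_j,p_j,q_j,r_j$ have coefficients of total absolute value at most $4M$. For the monomials containing $\rho$ the total is at most $2M\cdot mN$, and the substitution spreads it evenly over the $z_j$. Hence Lemma~\ref{perturb} applies to $A$ with $\Gamma=4M$. We put
\[
\eta=\frac{\gamma}{10^4\,\Gamma^2N^9},\qquad\Lambda=(I+\eta A)\Lambda_0,\qquad\sigma=mR^2+2\eta\tau.
\]

\subsection*{Satisfiable formulas}
Take the profile of Lemma~\ref{yes} and a vertex $\vec c$ with the cyclic orders given there. Let $\vec\xi=(\vec w,\vec p,\vec q,\vec r,\vec z)\in S(\vec c)$, and first let $\rho$ be either of $\pm1$. Obtain $\vec a'$ from $\vec a$ by setting $a_j$ to zero whenever $|w_j|\ge3$. In each block $\vec a'$ is supported in a pair of neighbors, so $f(\vec a')\ge0$. Each changed entry alters $f$ by at most $M$, and it contributes at least $M$ to the first sum in $\Phi$ by \eqref{cheat}. Thus $\Phi\ge0$, that is, $\Psi\ge\tau$ for $\rho=\pm1$.

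As $\Psi$ is an affine function of $\rho$, the same inequality holds for all $\rho\in[-1,1]$. In particular it holds for the mean of the $z_j$. So $A[\vec\xi]\ge\tau$ on $S(\vec c)$, and Lemma~\ref{perturb}(a) gives $\mu(\Lambda)^2\ge\sigma$.

\subsection*{Unsatisfiable formulas}
Let $\unsat(\varphi)\ge\delta$, and take any profile and any vertex $\vec c$. We build a random $\vec\xi\in S(\vec c)$. Choose a rotation in each block and a sign $\rho$, all uniformly and independently. The rotations determine $\vec w$. The pairs $P_\alpha=\{j\in J_\alpha:|w_j|=1\}$ are distributed as in Lemma~\ref{no}; let $\vec a$ be the vector given by that lemma. Put
\[
z_j=\rho,\qquad r_j=\rho(2a_j-1),\qquad
(p_j,q_j)=\begin{cases}(\rho,-\rho)&\text{if }|w_j|=1,\\(\sign w_j,\sign w_j)&\text{otherwise.}\end{cases}
\]
Each $w_j$ is uniform on $\{\pm1,\pm3,\dots,\pm(N-1)\}$, and $\rho$ is independent of $\vec w$ and $\vec a$. Hence $\E\,\vec\xi=\vec 0$. All $g_j$ vanish. So do all $h_j$, because $a_j=1$ only if $|w_j|=1$. Therefore
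\[
\E\,A[\vec\xi]=\tau+\E f(\vec a)\le\tau-\gamma m.
\]
By Lemma~\ref{perturb}(b) and the choice of $\eta$,
\[
\mu(\Lambda)^2\le\sigma-2\eta\gamma m+\eta\gamma m=\sigma-\eta\gamma m.
\]
On the other hand, $\mu(\Lambda)^2\le(1+\eta\Gamma)^2mR^2\le4mN^3$. It follows that
\[
\sigma\ge\Bigl(1+\frac{\eta\gamma}{4N^3}\Bigr)\mu(\Lambda)^2>(1+\varepsilon)^2\mu(\Lambda)^2
\qquad\text{whenever }\varepsilon\le\frac{\eta\gamma}{16N^3}.
\]
The last fraction is an absolute constant times $\delta^2/(D^6N^{18})$. Since $D\le\Delta k^2$ and $N=3k$, it is at least $\delta^2/(Ck^{30})$ for a constant $C$ that depends only on $B$. This is the value of $\varepsilon$ in the Proposition.

Finally, $\Lambda_0$ has an integral basis with entries of absolute value at most $2N$. The matrix $8mN\,A$ is integral, and $1/\eta$ is an integer bounded by a polynomial in $s/\delta$. Multiplying $\Lambda$ by $8mN/\eta$, and $\sigma$ by the square of this number, gives integral bases of the required size. This proves the Proposition. \qed

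\section*{Proof of Theorem 1}

Let $B$ and $\kappa$ be as in ETH, and put $c=\kappa/300$. Suppose that some algorithm approximates the covering radius within $1+d^{-15}$ in time $O(d^{cd})$. Let $\varphi$ be a $B$-formula with a large number $s$ of clauses. If $\varphi$ is not satisfiable, then $\unsat(\varphi)\ge1/s$. We apply the Proposition with
\[
\delta=1/s,\qquad\ell=\lfloor(\log_2s)/5\rfloor,
\]
which is allowed because $16^\ell\le s^{4/5}$. The rank is $d=\Theta(s/\log s)$, so the entries of the bases are polynomial in $d$. For large $s$ we have $\varepsilon\ge s^{-14}/C\ge d^{-15}$.

Run the algorithm on every lattice of the list. By (a) and (b), the formula is satisfiable if and only if the square of some output is at least the corresponding $\sigma$. For large $s$ we have $d\le s$ and $\ell\ge(\log_2s)/6$, so $d\log_2d\le270s$. The total time is at most
\[
2^d\,d^{cd}\,s^{O(1)}\le2^{(270c+o(1))s}=O(2^{\kappa s}),
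\]
contradicting ETH. \qed

\section*{Proof of Theorem 2}

Let $B$, $\delta$ and $\kappa$ be as in Gap-ETH. After decreasing $\delta$ we may assume that $1/\delta$ is an integer. Put $c=\kappa/6000$. Given $\varepsilon\le\varepsilon_0$, let $\ell$ be the largest integer with $\varepsilon\le\delta^2/(C\,2^{60\ell})$. We choose $\varepsilon_0$ so small that this always implies
\[
\ell\ge\max\{1,\,180/\kappa\}\qquad\text{and}\qquad\log_2(1/\varepsilon)\le61\ell.
\]
As $\ell$ is a constant, the Proposition applies to all $B$-formulas with sufficiently many clauses.

Suppose that some algorithm approximates the covering radius within $1+\varepsilon$ in time $O((1/\varepsilon)^{cd})$. Running it on every lattice of the list distinguishes satisfiable formulas from those with $\unsat(\varphi)\ge\delta$. Since $d\le45s/\ell$, this takes time at most
\[
2^d(1/\varepsilon)^{cd}\,s^{O(1)}\le2^{(45/\ell+2745c)s}\,s^{O(1)}\le2^{3\kappa s/4}\,s^{O(1)},
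\]
contradicting Gap-ETH. \qed

\section*{Remarks on related problems}

\begin{enumerate}
\item
The reduction is deterministic. Under the randomized versions of the two hypotheses, the theorems therefore hold for randomized algorithms: one repeats each call $O(d)$ times and takes the median. By binary search they also hold, with $\varepsilon/3$ in place of $\varepsilon$, for the promise problem of distinguishing $\mu(\Lambda)\le r$ from $\mu(\Lambda)>(1+\varepsilon)r$, which is the form used in \cite{gmr}.

\item
The facets of the Voronoi cell can be computed in time $2^{O(d)}$. So Theorem 1 remains true if their list is supplied for free. For the same reason, under ETH the covering radius cannot be reduced in time $d^{o(d)}$ to shortest or closest vector problems of rank $O(d)$.

\item
We have not tried to optimize the exponent $15$ or the constants $c$. The algorithm in Corollary 1 runs in time $d^{\,d+o(d)}$, and we do not know the best constant in the exponent. Nor do we know whether Theorem 2 follows from ETH alone.
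\end{enumerate}

\begin{thebibliography}{CFG+17}

\bibitem[AKS01]{aks}
M.~Ajtai, R.~Kumar and D.~Sivakumar, \emph{A sieve algorithm for the shortest lattice vector problem}, Proc. 33rd ACM Symposium on Theory of Computing (2001), 601--610.

\bibitem[AF92]{af}
D.~Avis and K.~Fukuda, \emph{A pivoting algorithm for convex hulls and vertex enumeration of arrangements and polyhedra}, Discrete Comput. Geom. \textbf{8} (1992), 295--313.

\bibitem[BD67]{bd}
E.S. Barnes and T.J. Dickson, \emph{Extreme coverings of $n$-space by spheres}, J. Austral. Math. Soc. \textbf{7} (1967), 115--127.

\bibitem[BL26]{bl}
H.~Bennett and P.~Ly, \emph{Hardness of the binary covering radius problem in large $\ell_p$ norms}, preprint (2026), arXiv:2603.03219.

\bibitem[CS88]{cs}
J.H. Conway and N.J.A. Sloane, \emph{Sphere packings, lattices and groups}, Springer-Verlag, New York, 1988.

\bibitem[CFG+17]{cygan}
M.~Cygan, F.V. Fomin, A.~Golovnev, A.S. Kulikov, I.~Mihajlin, J.~Pachocki and A.~Soca{\l}a, \emph{Tight lower bounds on graph embedding problems}, J. ACM \textbf{64} (2017), Article 18.

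\bibitem[Din16]{dinur}
I.~Dinur, \emph{Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover}, Electronic Colloquium on Computational Complexity, Report TR16-128 (2016).

\bibitem[DSV09]{dsv09}
M.~Dutour Sikiri\'c, A.~Sch\"urmann and F.~Vallentin, \emph{Complexity and algorithms for computing Voronoi cells of lattices}, Math. Comp. \textbf{78} (2009), 1713--1731.

\bibitem[DSV12]{dsv12}
M.~Dutour Sikiri\'c, A.~Sch\"urmann and F.~Vallentin, \emph{Inhomogeneous extreme forms}, Ann. Inst. Fourier \textbf{62} (2012), 2227--2255.

\bibitem[GMR05]{gmr}
V.~Guruswami, D.~Micciancio and O.~Regev, \emph{The complexity of the covering radius problem}, Comput. Complexity \textbf{14} (2005), 90--121.

\bibitem[HR12]{hr}
I.~Haviv and O.~Regev, \emph{Hardness of the covering radius problem on lattices}, Chicago J. Theoret. Comput. Sci. (2012).

\bibitem[IP01]{ip}
R.~Impagliazzo and R.~Paturi, \emph{On the complexity of $k$-SAT}, J. Comput. System Sci. \textbf{62} (2001), 367--375.

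\bibitem[IPZ01]{ipz}
R.~Impagliazzo, R.~Paturi and F.~Zane, \emph{Which problems have strongly exponential complexity?}, J. Comput. System Sci. \textbf{63} (2001), 512--530.

\bibitem[Kan87]{kannan}
R.~Kannan, \emph{Minkowski's convex body theorem and integer programming}, Math. Oper. Res. \textbf{12} (1987), 415--440.

\bibitem[LMS18]{lms}
D.~Lokshtanov, D.~Marx and S.~Saurabh, \emph{Slightly superexponential parameterized problems}, SIAM J. Comput. \textbf{47} (2018), 675--702.

\bibitem[MR17]{mr}
P.~Manurangsi and P.~Raghavendra, \emph{A birthday repetition theorem and complexity of approximating dense CSPs}, Proc. 44th International Colloquium on Automata, Languages, and Programming (2017).

\bibitem[Mic04]{micciancio}
D.~Micciancio, \emph{Almost perfect lattices, the covering radius problem, and applications to Ajtai's connection factor}, SIAM J. Comput. \textbf{34} (2004), 118--169.

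\bibitem[MV13]{mv}
D.~Micciancio and P.~Voulgaris, \emph{A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations}, SIAM J. Comput. \textbf{42} (2013), 1364--1391.

\bibitem[PY91]{py}
C.H. Papadimitriou and M.~Yannakakis, \emph{Optimization, approximation, and complexity classes}, J. Comput. System Sci. \textbf{43} (1991), 425--440.

\bibitem[SSV05]{ssv}
F.~Santos, A.~Sch\"urmann and F.~Vallentin, \emph{Lattice Delone simplices with super-exponential volume}, arXiv:math/0507119 (2005).

\bibitem[Val26]{vallentin}
F.~Vallentin, \emph{The complexity of computing the covering radius of a Euclidean lattice}, preprint (2026), arXiv:2609.35027.

\end{thebibliography}
\end{document}
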